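\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\Pb{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\Tr{\operatorname{Tr}}
\def\Rea{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}

\title[Long-range quantum Heisenberg ferromagnets]{Phase transition and critical exponents of quantum Heisenberg ferromagnets with long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isotropic quantum Heisenberg ferromagnet on $\Z^d$, with any spin and with couplings decaying no faster than $|x|^{-d-\alpha}$ for some $\alpha<d$. We prove that it orders at low temperature and that its spontaneous magnetization is continuous. For the chain with couplings of order $|x|^{-1-\alpha}$, $1/2<\alpha<1$, we obtain the non-classical critical exponents $\delta=(1+\alpha)/(1-\alpha)$ and $\eta=2-\alpha$.
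\end{abstract}

\maketitle

\section{Statement of the main results}

\subsection{Introduction}
The quantum Heisenberg ferromagnet is a lattice of quantum spins with a rotation invariant pair interaction that favours alignment. This paper is about its phase transition when the interaction has a power-law tail. The model is specified by two integers $d,n\geq1$ and a function $J$.

\begin{enumerate}
\item Let $N$ be odd and $\T=(\Z/N\Z)^d$. Each site $x\in\T$ carries a spin $n/2$. We denote by $\sigma_x=(\sigma_x^1,\sigma_x^2,\sigma_x^3)$ twice its spin operators, so that these are the Pauli matrices when $n=1$. For $B\subset\T$ we set $M_B=\sum_{x\in B}\sigma^3_x$, and $M=M_\T$.
\item The function $J:\Z^d\to[0,+\infty)$ is even, with $J(0)=0$ and $\sum_xJ(x)=1$. Writing $|\cdot|$ for the supremum norm, we assume that for some $c_0>0$ and $\alpha\in(d/2,d)$,
\begin{equation}\label{eq:J}
J(x)\geq c_0\,|x|^{-d-\alpha}\qquad\text{for all }x\neq0.
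\end{equation}
\end{enumerate}

\noindent
The Hamiltonian, in which we include the inverse temperature $\beta$, is
\begin{equation}\label{eq:H}
\cH=-\frac12\sum_{x\neq y}\beta J(x-y)\,\sigma_x\cdot\sigma_y,
\end{equation}
where $x-y$ is represented in $[-N/2,N/2]^d$. The pressure
$$p(\beta,h)=\lim_{N\to+\infty}p_N(\beta,h),\qquad p_N(\beta,h)=N^{-d}\ln\Tr e^{-\cH+hM},$$
exists and is even and convex in $h$. Its right derivative $m(\beta,h)\in[0,n]$ at $h\geq0$ is the magnetization. We set
$$m^*(\beta)=m(\beta,0)\qquad\text{and}\qquad\beta_c=\inf\{\beta:\ m^*(\beta)>0\}.$$
One has $\beta_c>0$, because the equilibrium state is unique at high temperature \cite[Section 6.2]{BR}. Finally, $\langle\cdot\rangle$ is the Gibbs state on $\T$ in zero field, and
$$\cV_N(R)=\langle M_B^2\rangle,\qquad B\text{ a cube of side }R.$$
The letters $c$ and $C$ stand for positive constants that depend only on the model.

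\begin{theorem}\label{theo:1}
Assume \eqref{eq:J} and set $\delta=\dfrac{d+\alpha}{d-\alpha}$.
\begin{enumerate}[$i)$]
\item For all $\beta>0$, one has $m^*(\beta)^2\geq n^2-C\beta^{-1/2}$. In particular $\beta_c<+\infty$.
\item The function $m^*$ is continuous on $[0,+\infty)$, and $m^*(\beta)\leq C(\beta-\beta_c)^{1/(\delta+1)}$ for $\beta\geq\beta_c$.
\item At $\beta=\beta_c$, for all $h>0$ and $R\geq1$,
$$m(\beta_c,h)\leq C\,h^{1/\delta}\qquad\text{and}\qquad\limsup_{N\to+\infty}\cV_N(R)\leq C\,R^{d+\alpha}.$$
\end{enumerate}
\end{theorem}

In dimension one, the bounds of Point $iii)$ are sharp. They also give the tail of the length $|\xi_0|$ of the cycle of the origin in the random permutation representation of the model, which is recalled in Section \ref{sec:eq}.

\begin{theorem}\label{theo:2}
Let $d=1$ and $1/2<\alpha<1$. Assume \eqref{eq:J} and $J(x)\leq C_0|x|^{-1-\alpha}$. At $\beta=\beta_c$, the following hold for all $h\in(0,1]$ and all integers $R,k\geq1$.
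\begin{enumerate}[$i)$]
\item $c\,h^{\frac{1-\alpha}{1+\alpha}}\leq m(\beta_c,h)\leq C\,h^{\frac{1-\alpha}{1+\alpha}}$.
\item $c\,R^{1+\alpha}\leq\liminf_N\cV_N(R)\leq\limsup_N\cV_N(R)\leq C\,R^{1+\alpha}$.
\item $c\,k^{-\frac{1-\alpha}{1+\alpha}}\leq\liminf_N\Pb(|\xi_0|\geq k)\leq\limsup_N\Pb(|\xi_0|\geq k)\leq C\,k^{-\frac{1-\alpha}{1+\alpha}}$.
\end{enumerate}
\end{theorem}

\begin{remark}
If \eqref{eq:J} holds with some $\alpha\leq d/2$, it holds with every larger one. The existence and the continuity of the transition are therefore proved for all $0<\alpha<d$. This range is optimal for $d=1,2$, where couplings proportional to $|x|^{-d-\alpha}$ with $\alpha\geq d$ produce no spontaneous magnetization \cite{MW,Bru}. We prove no lower bound at $\beta_c$ when $d\geq2$, and finite-range couplings are not covered.
\end{remark}

Point $ii)$ of Theorem \ref{theo:2} says that $\eta=2-\alpha$, in a spatially averaged sense. This value was predicted for isotropic ferromagnets by Fisher, Ma \& Nickel \cite{FMN}, see also Kosterlitz \cite{Kos} for chains. The value of $\delta$ is the one given by the hyperscaling relation.\\

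Long-range order is known through reflection positivity for classical Heisenberg models, and for quantum XY models and antiferromagnets \cite{DLS,FILS}. This property fails for the quantum ferromagnet \cite{Spe}. The critical behaviour of the latter has been computed on the complete graph, where the exponents are classical, see Bj\"ornberg, Fr\"ohlich \& Ueltschi \cite{BFU}. For long-range Ising models with $\alpha\leq d/2$, classical exponents are due to Aizenman \& Fern\'andez \cite{AF}. Beyond $d/2$, Slade \cite{Sla} and Lohmann, Slade \& Wallace \cite{LSW} treated the classical multicomponent $|\varphi|^4$ model, when both the coupling constant and $\alpha-d/2$ are small. The closest result without a small parameter concerns percolation, for which Hutchcroft \cite{Hut2} proved that $\delta=(d+\alpha)/(d-\alpha)$ when $d/3<\alpha<1$. We know of no earlier proof of Theorem \ref{theo:1} in this generality, and of no earlier determination of a non-classical exponent for a quantum Heisenberg ferromagnet.\\

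Our scheme of proof resembles the one used by Profeta \cite{Pro} for the maximum of a critical branching stable process. He writes a nonlinear integral equation with a controlled remainder and takes a Laplace transform, in which the leading terms cancel. He then bounds the transform on both sides, absorbs the remainder, and returns to the unknown function by monotonicity. Our analysis of the pressure has similar steps. The integral equation comes from a cut-off of the interaction, as in Hutchcroft \cite{Hut1}. The comparison of a long-range interaction with a mean-field one goes back to Lebowitz \& Penrose \cite{LP} and, scale by scale, to Dyson \cite{Dys}.

\subsection{An integral equation for $p$}\label{sec:eq}
We first recall two classical facts. They hold when $\beta J$ is replaced in \eqref{eq:H} by any even function $j\geq0$.\\

The first is the representation by random permutations, see T\'oth \cite{Tot} and Ueltschi \cite{Uel}. Put a spin $1/2$, with Pauli matrices $\tau_v$, at each point $v$ of $\Omega=\T\times\{1,\dots,n\}$. Then $\sigma_x$ is the restriction of $\sum_i\tau_{(x,i)}$ to the range of the projection $\Pi$ that symmetrizes the $n$ spins of each site. Let $U_\pi$ be the operator that permutes the spins according to $\pi$, and write $U_{uv}$ for a transposition. Since $\tau_u\cdot\tau_v=2U_{uv}-I$, the operator $e^{-\cH}\Pi$ is a positive multiple of
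\begin{equation}\label{eq:perm}
\exp\Big(\sum_{\{u,v\}}2j_{uv}\,(U_{uv}-I)\Big)\,\Pi,
\end{equation}
where $j_{uv}=j(x-y)$ if $u$ and $v$ lie above distinct sites $x$ and $y$, and $j_{uv}=0$ otherwise. This is the mean of $U_\pi$, where $\pi$ is a uniform permutation within each site, followed by transpositions at rates $2j_{uv}$ during one unit of time. In particular, its entries in the eigenbasis of the $\tau^3_v$ are nonnegative.

Let $\Pb$ be the law of $\pi$ biased by $2^{\text{number of cycles}}$. Taking the trace shows that, under $\langle\cdot\rangle$, the family $(\tau_v^3)$ is obtained by sampling $\pi$ from $\Pb$ and giving independent uniform signs to its cycles. Hence $\langle\sigma^3_x\sigma^3_y\rangle\geq0$. We write $|\xi\cap B|$ for the number of points of a cycle $\xi$ above $B\subset\T$, and $\xi_0$ for the cycle of $(0,1)$.\\

The second fact is the Lee--Yang theorem of Asano \cite{Asa} and Suzuki \& Fisher \cite{SF}. The form that we need is proved in the Appendix: for complex $g=(g_x)_{x\in\T}$,
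\begin{equation}\label{eq:LY}
Z(g):=\Tr\Big(e^{-\cH}e^{\sum_xg_x\sigma^3_x}\Big)=e^{n\sum_xg_x}\,F\big((e^{-2g_x})_{x\in\T}\big),
\end{equation}
where $F$ is a polynomial of degree at most $n$ in each variable, with no zero in the open unit polydisc. Let $B\neq\emptyset$. By Hurwitz's theorem, the even entire function $t\mapsto\langle e^{tM_B}\rangle$ has only imaginary zeros. As in Newman \cite{New}, Hadamard's factorization then gives numbers $y_k>0$, depending on $B$, such that
\begin{equation}\label{eq:prod}
\langle e^{tM_B}\rangle=\prod_k\Big(1+\frac{t^2}{y_k^2}\Big).
\end{equation}
Consequently, for real $t$,
\begin{equation}\label{eq:mom}
\langle e^{tM_B}\rangle\leq e^{t^2\langle M_B^2\rangle/2}\qquad\text{and}\qquad\langle M_B^4\rangle\leq3\langle M_B^2\rangle^2.
\end{equation}

We now fix $\beta>0$ and remove a mass $s\in[0,\beta]$ from the tail of the interaction. Let $a\in[0,\max\beta J]$ be the unique level such that $\sum_x\min(\beta J(x),a)=s$, and set
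$$j_s=(\beta J-a)^+,\qquad A_s=\{x:\ \beta J(x)>a\}.$$
Thus $j_0=\beta J$ and $j_\beta=0$, and $A_s$ is finite and nonempty for $0<s<\beta$. We denote by $p^{s}_N$, $m_N^s=\partial_hp_N^s$ and $p^{s}=\lim_Np_N^s$ the quantities associated with $j_s$, as functions of $h$. We also set
$$\gamma=\frac d\alpha-1\in(0,1),\qquad\text{so that}\qquad\frac1\delta=\frac{\gamma}{2+\gamma}.$$

\begin{lemma}\label{lem:eq}
Let $0<\varepsilon<s\leq\beta$, and let $N$ be so large that $A_\varepsilon\subset[-N/2,N/2]^d$. For all $h\geq0$,
\begin{equation}\label{eq:p}
p_N^{\varepsilon}(h)=p_N^{s}(h)+\int_\varepsilon^s\Big(\frac12\,m_N^u(h)^2+\rho_u(h)\Big)du,
\end{equation}
where the remainder satisfies
\begin{equation}\label{eq:rho}
|\rho_u(h)|\leq\frac32\Big(\frac{u}{\beta c_0}\Big)^{1+\gamma}\,\frac{m_N^u(h)}{h}.
\end{equation}
At $h=0$, the last ratio is to be read as $\partial_hm_N^u(0)$.
\end{lemma}

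\begin{proof}
Except for finitely many $u\in[\varepsilon,s]$, we have $-\partial_uj_u=1_{A_u}/|A_u|$. Write $\langle\cdot\rangle_h$ for the Gibbs state with couplings $j_u$ in the field $h$, and $m=m_N^u(h)=\langle\sigma^3_0\rangle_h$. Differentiating the trace in $u$ gives \eqref{eq:p} with
$$\rho_u(h)=\frac1{2|A_u|}\sum_{y\in A_u}\big(\langle\sigma_0\cdot\sigma_y\rangle_h-m^2\big).$$
Let $a$ be the level associated with $u$, and $r=(\beta c_0/a)^{1/(d+\alpha)}$. By \eqref{eq:J}, the nonempty set $A_u$ contains $\{0<|x|<r\}$, so $|A_u|\geq r^d$. Therefore $u\geq a|A_u|\geq\beta c_0|A_u|^{-\alpha/d}$, that is, $|A_u|^{-1}\leq(u/\beta c_0)^{1+\gamma}$. It remains to show that for $h>0$,
\begin{equation}\label{eq:cov}
\sum_{y\neq0}\big|\langle\sigma_0\cdot\sigma_y\rangle_h-m^2\big|\leq\frac{3m}{h},
\end{equation}
the case $h=0$ following by continuity.

We begin with the first two components. Let $\sigma_x^\pm=\sigma_x^1\pm\mathbf{i}\sigma_x^2$ and $S^\pm=\sum_x\sigma_x^\pm$. The operators $S^\pm$ and $M$ commute with the Hamiltonian, and $[M,S^+]=2S^+$, $[S^+,S^-]=4M$. By cyclicity of the trace, $\langle S^+S^-\rangle_h=e^{2h}\langle S^-S^+\rangle_h$, so that
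$$N^{-d}\langle S^-S^+\rangle_h=\frac{4m}{e^{2h}-1}\leq\frac{2m}h.$$
Each $\langle\sigma_x^-\sigma_y^+\rangle_h$ is nonnegative, since all the matrices involved have nonnegative entries. For $y\neq0$ we have $\sigma^1_0\sigma^1_y+\sigma^2_0\sigma^2_y=\frac12(\sigma_0^-\sigma_y^++\sigma_y^-\sigma_0^+)$. By translation invariance, these components contribute at most $2m/h$ to \eqref{eq:cov}.

For the third component we use analyticity, in the spirit of \cite{FR}. Set $w(g)=\partial_{g_0}\ln Z(g)$ on the domain where all $\Rea g_x>0$. Freeze the $g_x$ with $x\neq0$, put $\zeta=e^{-2g_0}$, and let $\zeta_1,\dots,\zeta_l$ be the roots of $F$ in this variable. Then $l\leq n$ and $|\zeta_i|\geq1$, so
$$w=n-l+\sum_{i=1}^l\frac{\zeta_i+\zeta}{\zeta_i-\zeta}$$
has a positive real part. At the constant field $h$, we have $w=m$ and $\partial_{g_y}w=\langle\sigma^3_0\sigma^3_y\rangle_h-m^2$. Let $e_y=\pm1$ be the sign of this covariance, and let $f(t)$ be the value of $w$ at $g_y=h(1+e_yt)/(1-e_yt)$. The function $f$ is holomorphic with positive real part on the unit disc. Carath\'eodory's inequality $|f'(0)|\leq2f(0)$ reads
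$$2h\sum_y\big|\langle\sigma^3_0\sigma^3_y\rangle_h-m^2\big|\leq2m,$$
and \eqref{eq:cov} follows.
\end{proof}

\begin{remark}
The transform adapted to Equation \eqref{eq:p} is
$$\cL[f](\lambda)=\sup_{h\geq0}\Big(f(h)-\frac{h^2}{2\lambda}\Big)=\sup_{\mu\geq0}\Big(f(\lambda\mu)-\frac{\lambda\mu^2}2\Big),\qquad\cL[f](0)=f(0).$$
It is a Laplace transform on the exponential scale: $\cL[p](\lambda)$ is the growth rate in $N^d$ of the Laplace transform of $z\mapsto\Tr e^{-\cH+\sqrt zM}$ at the point $N^d/2\lambda$. If $f$ is a pressure, the first supremum is attained in $[0,n\lambda]$, and the second shows that $\cL[f]$ is convex. Moreover $0\leq\cL[f](\lambda)-f(0)\leq n^2\lambda/2$.
\end{remark}

\begin{remark}
We shall see that the main term of \eqref{eq:p} is cancelled by a translation of $\lambda$, which leaves
$$\cL[p](\ell)=\cL[p^{s}](s+\ell)+O(s^{1+\gamma}).$$
The spontaneous magnetization is read on the left-hand side at $\ell=0$, where no regularity is available. On the right-hand side this point has moved to $\lambda=s$, and there the Lee--Yang theorem provides regularity at the scale $s$.
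\end{remark}

Section \ref{sec:2} deals with an arbitrary dimension and proves Theorem \ref{theo:1}. It first establishes general inequalities for transforms, then combines them with Equation \eqref{eq:p}, and finally lets $\ell\downarrow0$. Section \ref{sec:3} proves Theorem \ref{theo:2}. The additional ingredient there is that, on a line, rotating a block of spins costs little energy.

\section{The case of an arbitrary dimension}\label{sec:2}

\subsection{Preliminary lemmas}
For $s\in[0,\beta]$ and $\ell>0$, we set
$$q_s(\ell)=\frac{\cL[p^{s}](s+\ell)-\cL[p^{s}](s)}{\ell}\qquad\text{and}\qquad q=q_0.$$
By convexity, $q$ is nondecreasing. For $0\leq h\leq n\ell$ we have $m^*h\leq p(h)-p(0)\leq m(n\ell)h$. Thus $(m^*)^2/2\leq q(\ell)\leq m(n\ell)^2/2$, and
\begin{equation}\label{eq:q0}
0\leq q\leq\frac{n^2}2,\qquad\lim_{\ell\downarrow0}q(\ell)=\frac{m^*(\beta)^2}{2}.
\end{equation}
Pressures are $n$-Lipschitz in $h$, so they converge locally uniformly as $N\to+\infty$. Hence their transforms converge as well.

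\begin{lemma}\label{lem:conv}
For $0<\ell\leq s\leq\beta$,
$$q_s(\ell)\leq q_s(\ell/2)+\frac{4\ell}{s}\,q_s(2s).$$
\end{lemma}

\begin{proof}
It is enough to prove this with $p_N^s$ in place of $p^s$. By \eqref{eq:prod} with $B=\T$,
$$m_N^s(h)=h\,G(h^2),\qquad G(z)=\frac{2}{N^d}\sum_k\frac1{z+y_k^2}.$$
The Cauchy--Schwarz inequality gives $2(G')^2\leq GG''$. So $1/G$ is concave, and it is also strictly increasing and unbounded. Its inverse $z(\lambda)$, extended by $0$ for $\lambda\leq1/G(0)$, is therefore convex.

The derivative of $p_N^s(h)-h^2/2\lambda$ is $h(G(h^2)-1/\lambda)$, so this function has the unique maximizer $h=\sqrt{z(\lambda)}$. It follows that $\cL[p_N^s]$ has the derivative $Y(\lambda)=z(\lambda)/2\lambda^2$. This derivative is nonnegative and nondecreasing, and $\lambda^2Y(\lambda)$ is convex. For $0\leq u\leq s$, we get
$$s^2\,Y(s+u)\leq(s+u)^2\,Y(s+u)\leq\Big(1-\frac us\Big)s^2\,Y(s)+\frac us\,4s^2\,Y(2s).$$
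Averaging over $u\in[0,\ell]$ yields $q_s(\ell)\leq Y(s)+2(\ell/s)Y(2s)$. Finally, $Y(s)\leq q_s(\ell/2)$ and $Y(2s)\leq2q_s(2s)$ by monotonicity.
\end{proof}

The next lemma relates the pressure to the variance of a block. It plays the part of the inequality of Buckingham--Gunton and Fisher \cite{Fis}, whose proof relies on Griffiths' inequalities.

\begin{lemma}\label{lem:block}
For all $h>0$ and $R\geq1$,
$$p(h)-p(0)\geq\frac1{12R^d}\,\ln\Big(1+\frac{h^2}{4}\limsup_{N\to+\infty}\cV_N(R)\Big).$$
\end{lemma}

\begin{proof}
By the permutation representation and Jensen's inequality,
\begin{equation}\label{eq:jensen}
N^d\big(p_N(h)-p_N(0)\big)=\ln\E\Big[\prod_\xi\cosh(h|\xi|)\Big]\geq\E\Big[\sum_\xi\ln\cosh(h|\xi|)\Big].
\end{equation}
Take $\lfloor N/R\rfloor^d$ disjoint cubes $B$ of side $R$, and set $T_B=\sum_\xi|\xi\cap B|^2$. Since $\ln\cosh$ is increasing and superadditive on $[0,+\infty)$,
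$$\sum_\xi\ln\cosh(h|\xi|)\geq\sum_B\ln\prod_\xi\cosh(h|\xi\cap B|)\geq\sum_B\ln\Big(1+\frac{h^2}2T_B\Big).$$
Now $T_B$ is the conditional expectation of $M_B^2$ given $\pi$. Thus, by \eqref{eq:mom},
\begin{equation}\label{eq:TB}
\E[T_B]=\cV_N(R)\qquad\text{and}\qquad\E[T_B^2]\leq\langle M_B^4\rangle\leq3\cV_N(R)^2.
\end{equation}
The Paley--Zygmund inequality gives $\Pb(T_B\geq\cV_N(R)/2)\geq1/12$, and we conclude by letting $N\to+\infty$.
\end{proof}

\subsection{Analysis of Equation \eqref{eq:p}}

\begin{lemma}\label{lem:main}
Let $0<s\leq\beta$ and $\omega(s)=\frac32(s/\beta c_0)^{1+\gamma}$.
\begin{enumerate}[$i)$]
\item For all $\ell\geq0$,
$$\cL[p^{s}](s+\ell)-\omega(s)\leq\cL[p](\ell)\leq\cL[p^{s}](s+\ell)+\omega(s).$$
\item For all $0<\ell\leq s$,
\begin{equation}\label{eq:key}
q(\ell)-q(\ell/2)\leq\frac{4\ell}{s}\,q(2s)+\frac{10\,\omega(s)}{\ell}.
\end{equation}
\end{enumerate}
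\end{lemma}

\begin{proof}
Take $\varepsilon$ and $N$ as in Lemma \ref{lem:eq}, and set $\Psi(u)=\cL[p_N^u](u+\ell)$. This is a Lipschitz function on $[\varepsilon,s]$. Let $u$ be a point of differentiability of $\Psi$, outside the finite exceptional set of the proof of Lemma \ref{lem:eq}, and let $h$ attain the supremum that defines $\Psi(u)$. The function
$$u'\mapsto\Psi(u')-p_N^{u'}(h)+\frac{h^2}{2(u'+\ell)}$$
is nonnegative and vanishes at $u$. Its derivative at $u$ is thus zero, and \eqref{eq:p} gives
$$\Psi'(u)=\frac{h^2}{2(u+\ell)^2}-\frac12\,m_N^u(h)^2-\rho_u(h).$$
Since $h$ is a maximizer, $m_N^u(h)=h/(u+\ell)$, and the first two terms cancel. The ratio in \eqref{eq:rho} equals $1/(u+\ell)$ if $h>0$. If $h=0$, it is at most $1/(u+\ell)$ by the second order condition. Hence $|\Psi'(u)|\leq\omega(u)/u$, and by integration
$$\big|\cL[p_N^s](s+\ell)-\cL[p_N^\varepsilon](\varepsilon+\ell)\big|\leq\omega(s).$$
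We let $N\to+\infty$ and then $\varepsilon\downarrow0$. Because $\|\sigma_x\cdot\sigma_y\|\leq3n^2$, we have $|p^\varepsilon-p|\leq\frac32n^2\varepsilon$. As $\cL[p]$ is continuous on $[0,+\infty)$, Point $i)$ follows.

Point $i)$ implies that $|q_s(\ell)-q(\ell)|\leq2\omega(s)/\ell$ for every $\ell>0$. Replacing $q_s$ by $q$ in the three terms of Lemma \ref{lem:conv} costs at most $(2+4+4\ell^2/s^2)\,\omega(s)/\ell$, which proves Point $ii)$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:1}}
We first derive an a priori bound. Let $0<\ell\leq\sqrt\beta$ and
$$\epsilon(\ell)=\big(\ell^{\gamma}\beta^{-1-\gamma}\big)^{1/(2+\gamma)}.$$
If $\epsilon(\ell)\leq1$, then $s=\ell/\epsilon(\ell)$ lies in $[\ell,\beta]$ and satisfies $(s/\beta)^{1+\gamma}/\ell=\epsilon(\ell)$. So \eqref{eq:key} and \eqref{eq:q0} give $q(\ell)-q(\ell/2)\leq C\epsilon(\ell)$. If $\epsilon(\ell)>1$, the same bound holds because $q\leq n^2/2$. Summing over the points $2^{-k}\ell$, we obtain
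\begin{equation}\label{eq:apriori}
0\leq q(\ell)-\frac{m^*(\beta)^2}2\leq C\,\ell^{1/\delta}\,\beta^{-\frac{1+\gamma}{2+\gamma}}\qquad\text{for }0<\ell\leq\sqrt\beta,
\end{equation}
where $C$ does not depend on $\beta$.\\

\noindent
\emph{Order at low temperature.} For $s=\beta$ the spins do not interact, and $nh\leq p^\beta(h)\leq nh+\ln(n+1)$. Hence $0\leq\cL[p^\beta](\lambda)-n^2\lambda/2\leq\ln(n+1)$. Since $\omega(\beta)$ does not depend on $\beta$, Point $i)$ of Lemma \ref{lem:main} yields $q(\ell)\geq n^2/2-C/\ell$. We take $\ell=\sqrt\beta$, for which the right-hand side of \eqref{eq:apriori} equals $C\beta^{-1/2}$. This proves Point $i)$.\\

\noindent
\emph{Continuity.} Write $q(\beta,\ell)$ to display the temperature. The pressure is $\frac32n^2$-Lipschitz in $\beta$, so
\begin{equation}\label{eq:lip}
|q(\beta,\ell)-q(\beta',\ell)|\leq\frac{3n^2\,|\beta-\beta'|}{\ell}.
\end{equation}
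By \eqref{eq:apriori}, the function $(m^*)^2/2$ is a locally uniform limit of continuous functions on $(0,+\infty)$. It vanishes on $[0,\beta_c)$. It is therefore continuous on $[0,+\infty)$, and $m^*(\beta_c)=0$.\\

\noindent
\emph{The critical point.} Take $\beta=\beta_c$. Then \eqref{eq:apriori} and \eqref{eq:q0} show that $q(\ell)\leq C\ell^{1/\delta}$ for all $\ell>0$. We improve this exponent to $\gamma>1/\delta$ by absorbing the first term on the right-hand side of \eqref{eq:key}. For $\varepsilon>0$, set
$$w_\varepsilon(\ell)=\ell^\gamma+\varepsilon\,\ell^{1/\delta}\qquad\text{and}\qquad K_\varepsilon=\sup_{\ell>0}\frac{q(\ell)}{w_\varepsilon(\ell)}<+\infty.$$
Since $\gamma<1$, we may fix $L\geq1$ such that $8L^{\gamma-1}\leq\frac12(1-2^{-1/\delta})$. For $\ell\leq\beta_c/L$, we apply \eqref{eq:key} with $s=L\ell$. Using $w_\varepsilon(2L\ell)\leq2L^\gamma w_\varepsilon(\ell)$, this gives
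$$q(\ell)-q(\ell/2)\leq\big(8L^{\gamma-1}K_\varepsilon+C\big)\,w_\varepsilon(\ell),$$
with $C$ independent of $\varepsilon$. We sum over the points $2^{-k}\ell$, using $w_\varepsilon(2^{-k}\ell)\leq2^{-k/\delta}w_\varepsilon(\ell)$ and $q(0+)=0$. We find that $q(\ell)\leq(K_\varepsilon/2+C)\,w_\varepsilon(\ell)$. This also holds for $\ell>\beta_c/L$, after increasing $C$, because $q$ is bounded. Thus $K_\varepsilon\leq2C$, and letting $\varepsilon\downarrow0$,
\begin{equation}\label{eq:qc}
q(\beta_c,\ell)\leq C\ell^\gamma\qquad\text{for all }\ell>0.
\end{equation}

We now invert the transform. By definition, $p(h)-p(0)\leq h^2/2\ell+\ell q(\ell)$ for every $\ell>0$. The choice $\ell=h^{2/(2+\gamma)}$ gives
\begin{equation}\label{eq:pup}
p(\beta_c,h)-p(\beta_c,0)\leq C\,h^{1+1/\delta}=C\,h^{\frac{2d}{d+\alpha}}.
\end{equation}
Since $m$ is nonnegative and nondecreasing, $h\,m(h)\leq p(2h)-p(0)$. This proves the first bound of Point $iii)$. The second one follows from \eqref{eq:pup} and Lemma \ref{lem:block} with $h=R^{-(d+\alpha)/2}$.

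Finally, for $\beta>\beta_c$, the bounds \eqref{eq:lip} and \eqref{eq:qc} give
$$\frac{m^*(\beta)^2}2\leq q(\beta,\ell)\leq C\ell^\gamma+\frac{3n^2(\beta-\beta_c)}{\ell}.$$
We take $\ell=(\beta-\beta_c)^{1/(1+\gamma)}$ and note that $\gamma/(2+2\gamma)=1/(\delta+1)$. This completes Point $ii)$.
\qed

\section{The case $d=1$}\label{sec:3}

We work under the assumptions of Theorem \ref{theo:2}, and all constants are uniform in $\beta\leq\beta_c+1$. The aim is to show that if one block has a small variance, then the pressure is too flat at $h=0$ for the model to be ordered or critical. Such finite-size criteria usually come from correlation inequalities, as in Simon \cite{Sim}. We use instead the argument of Mermin \& Wagner \cite{MW}. It rests on Bogoliubov's inequality (see \cite{DLS}): for self-adjoint operators $A$ and $\Theta$,
\begin{equation}\label{eq:Bog}
\big|\langle[\Theta,A]\rangle\big|^2\leq\langle A^2\rangle\,\big\langle[\Theta,[\cH,\Theta]]\big\rangle.
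\end{equation}

\subsection{Preliminary lemma}

\begin{lemma}\label{lem:twist}
There is a constant $C_1$ such that, for all integers $L\geq3$ and $R\geq1$ with $LR\leq N/2$,
$$\cV_N(LR)\leq\left(3L+C_1L^2\sqrt{\frac{\cV_N(R)}{R^{1+\alpha}}}\,\right)\cV_N(R).$$
\end{lemma}

\begin{proof}
Write $\cV=\cV_N(R)$, and split an interval of $LR$ sites into $L$ blocks of $R$ sites. There are at most $3L$ ordered pairs $(B,B')$ of equal or adjacent blocks. Each of them satisfies $\langle M_BM_{B'}\rangle\leq\cV$, by the Cauchy--Schwarz inequality.

For any other pair, the function $\theta_x=(1-\operatorname{dist}(x,B)/R)^+$ equals $1$ on $B$ and $0$ on $B'$. We apply \eqref{eq:Bog} with
$$\Theta=\sum_x\theta_x\sigma^3_x\qquad\text{and}\qquad A=\sum_{x\in B}\sum_{y\in B'}\sigma_x^1\sigma_y^2.$$
We have $[\Theta,A]=2\mathbf{i}\sum_{x\in B,\,y\in B'}\sigma_x^2\sigma_y^2$, so rotation invariance gives $|\langle[\Theta,A]\rangle|=2\langle M_BM_{B'}\rangle$. By rotation invariance, the Cauchy--Schwarz inequality and \eqref{eq:mom}, we also have $\langle A^2\rangle\leq\langle M_B^4\rangle\leq3\cV^2$. Next,
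$$[\Theta,[\Theta,\sigma_x\cdot\sigma_y]]=4(\theta_x-\theta_y)^2\big(\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y\big).$$
With $\Gamma(z)=\langle\sigma^3_0\sigma^3_z\rangle\geq0$, this yields
$$D:=\big\langle[\Theta,[\cH,\Theta]]\big\rangle=4\beta\sum_{z\neq0}J(z)\Gamma(z)\sum_x(\theta_x-\theta_{x+z})^2\leq C\sum_{z\neq0}|z|^{-1-\alpha}\,R\min\Big(\frac{z^2}{R^2},1\Big)\Gamma(z).$$
As $\alpha<1$, the coefficient of $\Gamma(z)$ in the last sum is at most $R^{-\alpha}$ for $|z|\leq R$. It is at most $k^{-1-\alpha}R^{-\alpha}$ for $kR<|z|\leq(k+1)R$. If $I$ is an interval of at most $R$ sites, then $B+I$ is covered by two disjoint intervals of $R$ sites. Since $\Gamma\geq0$, it follows that
$$R\sum_{z\in I}\Gamma(z)\leq\langle M_BM_{B+I}\rangle\leq2\cV.$$
Hence $D\leq C\cV R^{-1-\alpha}$. Inequality \eqref{eq:Bog} now reads $\langle M_BM_{B'}\rangle\leq C\cV\sqrt{\cV R^{-1-\alpha}}$, and it remains to sum over the at most $L^2$ pairs.
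\end{proof}

\subsection{Analysis of the block variances}

\begin{lemma}\label{lem:crit}
There is a constant $\varepsilon_0>0$ with the following property. If $\beta\leq\beta_c+1$ and
\begin{equation}\label{eq:hyp}
\liminf_{h\downarrow0}\ h^{-\frac2{1+\alpha}}\big(p(\beta,h)-p(\beta,0)\big)>0,
\end{equation}
then $\liminf_N\cV_N(R)\geq\varepsilon_0R^{1+\alpha}$ for every $R\geq1$.
\end{lemma}

\begin{proof}
Fix an integer $L$ so large that $\kappa=\ln4/\ln L<\alpha^2$, and set $\varepsilon_0=(C_1L)^{-2}$. Suppose that for some $R$, the inequality $\cV_N(R)\leq\varepsilon_0R^{1+\alpha}$ holds for infinitely many $N$. Consider such an $N$, with $N\geq2LR$. By Lemma \ref{lem:twist} and since $4\leq L^\alpha$,
$$\cV_N(LR)\leq4L\,\cV_N(R)\leq\varepsilon_0(LR)^{1+\alpha}.$$
We may therefore iterate. If $k$ is the largest integer with $L^kR\leq N/2$, then
$$\cV_N(L^kR)\leq(4L)^k\,\cV_N(R)\leq N^{1+\kappa}n^2R^2.$$
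The torus splits into at most $2L$ intervals of at most $L^kR$ sites, and $\cV_N$ is nondecreasing because $\Gamma\geq0$. Hence $\langle M^2\rangle\leq4L^2n^2R^2N^{1+\kappa}$, and \eqref{eq:mom} gives
$$p_N(h)-p_N(0)\leq2L^2n^2R^2\,N^\kappa h^2.$$

Next, we compare both $p$ and $p_N$ with the pressure of an interval of $N$ sites with free ends. For $p$, we cut the line into such intervals, and for $p_N$ we open the torus. In both cases the Hamiltonian changes, per site, by an operator of norm at most $CN^{-1}\sum_z\min(|z|,N)J(z)\leq CN^{-\alpha}$. So $|p_N-p|\leq CN^{-\alpha}$, uniformly in $h$. For $h=N^{-(\alpha+\kappa)/2}$, we obtain
$$p(h)-p(0)\leq(2L^2n^2R^2+C)\,h^{\frac{2\alpha}{\alpha+\kappa}}.$$
Since $\kappa<\alpha^2$, this exponent is larger than $2/(1+\alpha)$. As $N$ is arbitrarily large, this contradicts \eqref{eq:hyp}.
\end{proof}

\subsection{Proof of Theorem \ref{theo:2}}
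The upper bounds in Points $i)$ and $ii)$ are contained in Theorem \ref{theo:1}.

Let $\beta\leq\beta_c+1$ be such that $m^*(\beta)>0$. Then $p(h)-p(0)\geq m^*h$, so \eqref{eq:hyp} holds because $2/(1+\alpha)>1$. For $h\in(0,1]$, we combine Lemmas \ref{lem:crit} and \ref{lem:block} with $R=\lceil h^{-2/(1+\alpha)}\rceil$, and get
\begin{equation}\label{eq:plow}
p(\beta,h)-p(\beta,0)\geq\frac1{24}\ln\Big(1+\frac{\varepsilon_0}4\Big)\,h^{\frac2{1+\alpha}}.
\end{equation}
By definition, $\beta_c$ is a limit of such values of $\beta$. The pressure is continuous, so \eqref{eq:plow} holds at $\beta_c$ too. Since $h\,m(h)\geq p(h)-p(0)$, this proves Point $i)$. It also shows that \eqref{eq:hyp} holds at $\beta_c$, and a second application of Lemma \ref{lem:crit} proves Point $ii)$.\\

We turn to Point $iii)$, with $\beta=\beta_c$. The law of $\pi$ is invariant under translations, and under relabelling the points of a site. For any function $\varphi$ and any $B\subset\T$, we thus have
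\begin{equation}\label{eq:size}
\E\Big[\sum_\xi\varphi(|\xi|)\,|\xi\cap B|\Big]=n\,|B|\;\E\big[\varphi(|\xi_0|)\big].
\end{equation}
The function $t\mapsto t^{-1}\ln\cosh t$ is increasing. So \eqref{eq:jensen} and \eqref{eq:size} give
$$p_N(1/k)-p_N(0)\geq\frac{n\ln\cosh1}{k}\;\Pb(|\xi_0|\geq k),$$
and the upper bound follows from \eqref{eq:pup}. Summing this upper bound, we also obtain
$$\limsup_{N\to+\infty}\ \E\big[|\xi_0|\,1_{\{|\xi_0|<k\}}\big]\leq Ck^{\frac{2\alpha}{1+\alpha}}.$$

For the lower bound, let $B$ be an interval of $R=\lceil C_2k^{2/(1+\alpha)}\rceil$ sites. By \eqref{eq:size}, for $N$ large, the cycles shorter than $k$ contribute at most $CRk^{2\alpha/(1+\alpha)}$ to $\E[T_B]=\cV_N(R)$. By Point $ii)$, this is at most $\cV_N(R)/2$ if the constant $C_2$ is large enough. For the other cycles, H\"older's inequality gives
$$\frac{\cV_N(R)}2\leq\E\Big[\sum_{|\xi|\geq k}|\xi\cap B|\Big]^{2/3}\,\E\Big[\sum_\xi|\xi\cap B|^4\Big]^{1/3}\leq\big(nR\,\Pb(|\xi_0|\geq k)\big)^{2/3}\big(3\cV_N(R)^2\big)^{1/3},$$
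where we used \eqref{eq:size}, the bound $\sum_\xi|\xi\cap B|^4\leq T_B^2$, and \eqref{eq:TB}. Therefore, for $N$ large,
$$\Pb(|\xi_0|\geq k)\geq\frac{c\sqrt{\cV_N(R)}}{R}\geq c\,R^{-\frac{1-\alpha}2}\geq c\,k^{-\frac{1-\alpha}{1+\alpha}}.$$
\qed

\section{Appendix}

For completeness, we prove \eqref{eq:LY} by the contraction method of Asano \cite{Asa}. The case of a single transposition is a form of the partial symmetrization property of Borcea, Br\"and\'en \& Liggett \cite{BBL}. We index the eigenbasis of the $\tau_v^3$ by the set $X\subset\Omega$ of spins equal to $-1$, and write $z^X=\prod_{v\in X}z_v$.

\begin{lemma}\label{lem:app}
Let $A$ be a limit of products of matrices $(1-\theta)I+\theta U_{uv}$ with $\theta\in[0,1]$. Then the polynomial $\sum_XA_{X,X}\,z^X$ has no zero in the open unit polydisc.
\end{lemma}

\begin{proof}
Call a matrix $A$ admissible if $F_A(z,w)=\sum_{X,Y}A_{X,Y}\,z^Xw^Y$ has no zero in the open unit polydisc. All the matrices considered fix the basis vector $\emptyset$, so $F_A(0,0)=1$. By Hurwitz's theorem, admissibility thus passes to limits.

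For $A=(1-\theta)I+\theta U_{uv}$, the polynomial $F_A$ is the product of nonvanishing factors $1+z_tw_t$, $t\neq u,v$, and of
$$(1-\theta)(1+z_uw_u)(1+z_vw_v)+\theta\,(1+z_uw_v)(1+z_vw_u).$$
If this vanishes, the cross-ratio of $z_u,z_v,-1/w_u,-1/w_v$ is negative. These four points of the Riemann sphere then lie on a circle, on which the first two separate the last two. This is impossible: the intersection of that circle with the unit disc is connected, and it contains the first two points only. So $A$ is admissible.

Suppose next that $a+bx+b'y+exy\neq0$ whenever $|x|,|y|<1$. Taking $x=y$ shows that $a\neq0$ and $|e|\leq|a|$. Hence the contracted polynomial $a+et$ has no zero with $|t|<1$. If $A$ and $A'$ are admissible, we contract each pair $(x_v,y_v)$ in $F_A(z,x)F_{A'}(y,w)$. We find that
$$\sum_{X,Y,W}A_{X,Y}A'_{Y,W}\,z^Xt^Yw^W$$
has no zero in the open polydisc. Letting every $t_v\uparrow1$, Hurwitz's theorem shows that $AA'$ is admissible. The matrix of the statement is therefore admissible, and contracting each pair $(z_v,w_v)$ in $F_A$ gives the result.
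\end{proof}

For $t\geq0$ we have $e^{t(U_{uv}-I)}=(1-\theta)I+\theta U_{uv}$ with $\theta=(1-e^{-2t})/2$. Moreover, $\Pi$ is the limit as $t\to+\infty$ of $\exp\big(t\sum(U_{uv}-I)\big)$, where the sum runs over the pairs lying above a common site. By the Lie--Trotter formula, Lemma \ref{lem:app} applies to the matrix \eqref{eq:perm}. Setting $z_{(x,i)}=e^{-2g_x}$ for all $i$ yields \eqref{eq:LY}.

\end{document}
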